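# Entire parametrizations of rationally connected varieties over local fields

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $X$ be a smooth variety over a field $K$. A morphism $f:\mathbb P^1\to X$ is *very free* if $f^*T_X$ is ample. A proper $X$ is *separably rationally connected* if it has a very free curve over $\bar K$. Two $K$-points are *R-equivalent* if a chain of $K$-morphisms $\mathbb P^1\to X$, joined at $K$-points, leads from one to the other.

Kollár proved that, over a local field, every $K$-point of a separably rationally connected variety lies on a very free curve defined over $K$. He deduced that the $R$-equivalence classes are open and finite in number [Ko2, 1.4–1.5]. For projective $X$, he later showed that any finite subset of one class lies on a single very free curve [Ko3, Thm. 23]. Large finite fields are treated in [KS], and open varieties over algebraically closed fields in [XX].

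In all these results the source has dimension one. The strongest conclusion one could hope for is a parametrization of $X$ by $\dim X$ free variables. This is obtained in [Ko2, 1.8] for certain fibrations over $\mathbb P^1$. We show that such a parametrization always exists if entire functions of very slow growth are allowed in place of polynomials. Moreover, a single parametrization covers a whole $R$-equivalence class.

*Definition* 1.1. A *local field* $K$ is $\mathbb R$, $\mathbb C$, or a finite extension of $\mathbb Q_p$ or $\mathbb F_p((t))$. Let $\mathbb C_K$ be the completion of $\bar K$. Analytic spaces are Berkovich spaces if $K$ is nonarchimedean and complex spaces otherwise. A holomorphic map is defined over $\mathbb R$ if it commutes with conjugation.

An *entire map* $F:\mathbb A^n\to X$ is a morphism of the associated analytic spaces. Let $B(r)\subset\mathbb A^n$ be the open polydisc of radius $r$ about $0$. If $X\subset\mathbb P^N$, set
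$$T_F(r)=\inf\ \log\frac{\sup_{B(r)}\max_l|f_l|}{\max_l|f_l(0)|}.$$
The infimum is over all ways of writing $F=(f_0:\dots:f_N)$ on $B(r)$ with analytic functions without common zeros. Algebraic morphisms have $T_F(r)=O(\log r)$. Over $\mathbb C$, the Nevanlinna characteristic is at most $T_F+O(1)$.

THEOREM 1.2. *Let $K$ be a local field, $X$ a smooth, proper, separably rationally connected $K$-variety of dimension $n\ge1$, and $x\in X(K)$. There is an entire map $F:\mathbb A^n\to X$, defined over $K$, such that*:

1. *$F(0)=x$ and $F$ is étale at $0$.*
2. *For every $r$ there is a $K$-analytic family of very free curves $f_z:\mathbb P^1\to X$, $z\in B(r)$, with $f_z(\infty)=x$ and $f_z(0)=F(z)$.*
3. *Every point of $X(\mathbb C_K)$ is the image of a point of $\mathbb C_K^n$ where $F$ is étale.*

*If $X$ is projective, we can also achieve that*:

4. *For every finite separable extension $L/K$, the set $F(L^n)$ is exactly the $R$-equivalence class of $x$ in $X(L)$.*
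5. *$T_F(r)=O((\log r)^c)$ with $c=2^{n+3}$.*

The curve $f_0$ in (1.2.2) gives back [Ko2, 1.4], which is also the starting point of our construction.

COROLLARY 1.3. *Let $X$ be a smooth, proper, separably rationally connected variety of dimension $n$ over a local field $K$.*

1. *If $X(K)\neq\emptyset$, then $K(X)$ embeds in the field of $K$-meromorphic functions on $\mathbb A^n$.*
2. *If $X$ is projective, then $X(K)$ is a disjoint union of finitely many sets $F_i(K^n)$ with $F_i$ entire. For $K=\mathbb R$ these are the connected components of $X(\mathbb R)$.*

Over $p$-adic fields the hypothesis on $X$ is necessary. This contrasts with the complex case, where abelian varieties are covered by $\mathbb C^n$.

THEOREM 1.4. *Let $X$ be a smooth, projective, geometrically connected variety of dimension $n$ over a finite extension of $\mathbb Q_p$. If some entire map $\mathbb A^n\to X$ is étale at a point, then $X$ is rationally connected.*

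COROLLARY 1.5. *Let $X$ be a smooth, projective, geometrically connected variety of dimension $n$ over a local field $K$ of characteristic zero, with $X(K)\ne\emptyset$. Then $X$ is rationally connected if and only if there is an entire map $F:\mathbb A^n\to X$ over $K$, étale at a point, with $T_F(r)=O((\log r)^c)$ for some $c$. For $p$-adic $K$ the growth condition can be omitted.*

*Remark* 1.6. The closest results over $\mathbb C$ that I know are due to Campana and Winkelmann. They construct dense entire curves in rationally connected manifolds [CW2]. They also prove that a nondegenerate map from $\mathbb C^n$ of order less than $2$ forces rational connectedness [CW1], and (1.2.5) is a converse to this.

Complex approximation theorems and Oka properties are studied in [Go] and [DGX]. I make no claim of novelty for the bare existence of a dominant holomorphic map when $K=\mathbb C$.

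The gluing in Section 2 is an analytic relative of the smoothing of combs in [Ko2]. Covers of high degree are used in a related gluing problem in [XX]. The iteration of shears in Section 3 is modeled on the push-out construction of Fatou–Bieberbach domains [DE].

*Remark* 1.7. We do not prove that $X$ is unirational over $K$. To my knowledge this is open even for Del Pezzo surfaces of degree $1$ over $\mathbb Q_p$. The degrees of the curves in our construction tend to infinity with $r$. No attempt is made to optimize $c$.

## 2. Gluing lemmas

In Sections 2 and 3, $X$ is any smooth $K$-variety of dimension $n\geq 1$ and $x\in X(K)$. Fix a number $q\in|K^*|$ with $q\ge4$. Vectors carry the maximum norm.

Fix a $K$-analytic isomorphism of a neighborhood of $x$ with $B(1)$, taking $x$ to $0$. We call this neighborhood *the chart*. When $X\subset\mathbb P^N$, we choose coordinates so that $x=(1:0:\dots:0)$, and we take the chart so small that $|x_l/x_0|\le1$ on it. A change of projective coordinates alters $T_F$ by $O(1)$.

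*Definition* 2.1. Let $S$ be an open polydisc, $R\ge1$ and $0<\varepsilon\le1$. An *$(R,\varepsilon)$-family* over $S$ is an analytic map
$$\Phi:S\times\mathbb P^1\times B(\varepsilon)\to X,\qquad(s,\lambda,w)\mapsto\Phi(s,\lambda,w),$$
which sends the region $R<|\lambda|\le\infty$ into the chart and there has the form
$$\Phi(s,\lambda,w)=w\lambda^{-1}+O(\lambda^{-2}).$$
We may always increase $R$ and decrease $\varepsilon$.

By GAGA, every member $f=\Phi(s,\cdot,w)$ is algebraic. The derivatives $\partial\Phi/\partial w_i$ are sections of $f^*T_X(-[\infty])$ which generate its fiber at $\infty$. Hence *every member is very free*. If $X\subset\mathbb P^N$, the common degree of the members is denoted by $\deg\Phi$.

The next result turns a disc variable of the base into the coordinate on a new $\mathbb P^1$.

PROPOSITION 2.2. *Let $\rho\ge q^2$ be a power of $q$, and choose $\gamma\in K$ with $|\gamma|=\rho/q^4$. Let $b_0=0,b_1,\dots,b_a$ be elements of a finite Galois extension $L/K$ at mutual distances $\ge2\rho$. Put $z_i=z-b_i$. For each $i$ let $\Phi_i(s,z,\lambda,w)$ be an $(R,\varepsilon)$-family over $S\times\{|z_i|<\rho\}$, defined over $L$, where $S$ is centered at $0$. Let $k\ge2$ be an integer such that*
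$$2^{n+5}(a+2)R^2\le\varepsilon q^{k/2}.\tag{2.2.1}$$
*Then there is a $(\rho+\max|b_i|,\ q^{-4k})$-family $\Psi(s,z,v)$ over $S$ such that, for $|z_i|<\rho/q$,*
$$\Psi(s,z,v)=\Phi_i\bigl(s,z,(z_i/\gamma)^k,w_i(s,z,v)\bigr).\tag{2.2.2}$$
*Here $w_i$ is analytic, divisible by $z_i^{k-1}$, and $|w_i|\le\varepsilon q^{-k/2}$. Outside the discs $|z_i|\le\rho/q^2$, the map $\Psi$ takes values in the chart.*

*If $\operatorname{Gal}(L/K)$ permutes the pairs $(b_i,\Phi_i)$, then $\Psi$ is defined over $K$ and $w_i$ over $K(b_i)$.*

*Proof.* Let $\mathcal A$ be the Banach algebra of bounded $L$-analytic functions of $(s,v)\in S\times B(q^{-4k})$. Let $\mathcal B_i$ be the Banach algebra of Laurent series $g=\sum_{l\in\mathbb Z}g_lz_i^l$ over $\mathcal A$ with finite norm
$$\|g\|_i=\sum_l\|g_l\|\max\{(\rho/q^2)^l,(\rho/q)^l\}.$$
Its elements are analytic on the annulus $\rho/q^2<|z_i|<\rho/q$. The elements of the subalgebra $\mathcal B_i^+$ of power series are analytic on $|z_i|<\rho/q$. In both cases the norm bounds the absolute value.

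Put $\lambda_i=(z_i/\gamma)^k$. Then $\|\lambda_i\|_i=q^{3k}$ and $\|\lambda_i^{-1}\|_i=q^{-2k}$.

In the chart, Cauchy's inequalities give
$$\Phi_i=w\lambda^{-1}+\sum_{l\ge0,\ m\ge2,\ \beta}c_{lm\beta}(s)\,z_i^l\lambda^{-m}w^\beta,\qquad|c_{lm\beta}|\le\rho^{-l}R^m\varepsilon^{-|\beta|}.$$
Substitute $\lambda=\lambda_i$ and $w=w_i$, where $w_i\in(\mathcal B_i^+)^n$ and $\|w_i\|_i\le\varepsilon/4$. The result is $w_i\lambda_i^{-1}+g_i(w_i)$ with $g_i(w_i)\in\mathcal B_i^n$. By (2.2.1) we have $Rq^{-2k}\le1/2$. Summing geometric series, we obtain
$$\|g_i(w_i)\|_i\le\Gamma,\qquad\|g_i(w_i)-g_i(w_i')\|_i\le\frac\Gamma\varepsilon\|w_i-w_i'\|_i,\qquad\text{where }\Gamma=2^{n+4}R^2q^{-4k}.$$

Let $g_i^-$ be the part of $g_i(w_i)$ with negative exponents, and let $r_i$ be its coefficient of $z_i^{-1}$. Set
$$u=\sum_jg_j^-+\frac{v-\sum_jr_j}{z}.$$
This function is analytic for $z$ in
$$\Omega=\{z\in\mathbb P^1:\ |z_j|>\rho/q^2\text{ for all }j\},$$
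and $u=vz^{-1}+O(z^{-2})$ at $\infty$.

For $j\ne i$, the expansion of $z_j^{-1}$ at $b_i$ lies in $\mathcal B_i^+$ and has norm $(|b_i-b_j|-\rho/q)^{-1}\le q^2/\rho$. Thus every $\|u\|_i$, and also $\sup_\Omega|u|$, is at most
$$2(a+1)\Gamma+q^{-4k}\le(2a+3)\Gamma<1.$$

We need $w_i\lambda_i^{-1}+g_i(w_i)=u$ on the $i$th annulus. Equivalently,
$$w_i=\lambda_i\bigl(u-g_i(w_i)\bigr)\qquad(i=0,\dots,a).\tag{2.2.3}$$
The series $u-g_i(w_i)$ has no exponent below $-1$. So the right side of (2.2.3) is a power series divisible by $z_i^{k-1}$. Its norm is at most
$$(2a+4)\Gamma q^{3k}\le\varepsilon q^{-k/2}\le\varepsilon/4.$$
Its Lipschitz constant as a function of $(w_0,\dots,w_a)$ is at most $(2a+3)\Gamma q^{3k}/\varepsilon\le1/4$. Hence (2.2.3) has a unique solution with all $\|w_i\|_i\le\varepsilon/4$.

Define $\Psi$ by (2.2.2) on the discs and by $u$, read in the chart, on $\Omega$. These definitions agree on the overlaps. Under the last assumption the Galois group permutes the equations (2.2.3), so the descent statement follows from uniqueness. □

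LEMMA 2.3. *Assume that $X\subset\mathbb P^N$.*

1. *An $(R,\varepsilon)$-family of degree $d$ can be written as $(P_0:\dots:P_N)$, where the $P_l$ are polynomials in $\lambda$ with analytic coefficients and no common zero, and $P_0$ is monic of degree $d$. If $R'>R$, then $|P_l|\le(2R')^d$ for $|\lambda|\le R'$.*
2. *In (2.2), if $R\deg\Phi_i\le q^{2k}$ for every $i$, then $\deg\Psi=k\sum_i\deg\Phi_i$.*

*Proof.* The pullback of the hyperplane $(x_0=0)$ is finite and flat of degree $d$ over $S\times B(\varepsilon)$, and it lies in $|\lambda|\le R$. Let $P_0$ be its monic equation and put $P_l=P_0\cdot\Phi^*(x_l/x_0)$. These functions are analytic for finite $\lambda$ and have a pole of order at most $d$ at $\infty$, so they are polynomials. On $|\lambda|=R'$ we have $|P_l|\le|P_0|\le(2R')^d$. The maximum principle gives (1).

For (2), fix $(s,v)$ and count the zeros of $\Psi^*x_0$. There are none in $\Omega$. In the $i$th disc they are the zeros of $P_0(s,z,\lambda_i,w_i)$, where $P_0$ belongs to $\Phi_i$. Put $d=\deg\Phi_i$. On the circle $|z_i|=\rho q^{-3/2}$ we have
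$$|P_0\lambda_i^{-d}-1|\le(1+Rq^{-5k/2})^d-1<1.$$
By Rouché's theorem, or its nonarchimedean version, there are $kd$ zeros. □

Next we construct the families that will be glued.

*Definition* 2.4. For $L\supset K$, let $V(L)$ be the set of points $f(0)$, where $f:\mathbb P^1_L\to X_L$ is very free and $f(\infty)=x$.

A *patch* over a finite separable extension $L/K$ is an $(R,\varepsilon)$-family $\Phi$ over $B(1)$, for some $R$ and $\varepsilon$, which is defined over $L$ and for which $\varphi=\Phi(\cdot,0,0)$ is an open embedding. Its *core* is $\varphi(B(q^{-8}))$.

LEMMA 2.5.

1. *If $L/K$ is finite separable and $y\in V(L)$, there is a patch over $L$ with $\varphi(0)=y$.*
2. *Every $y\in V(\mathbb C_K)$ lies in the core of some patch.*

*Proof.* Let $f$ be a very free curve with $f(\infty)=x$ and $f(0)=y$. Replace $f(\lambda)$ by $f(\lambda^2)$. Then the derivative of $f$ at $\infty$ vanishes, and $H^1(f^*T_X(-2[\infty]-[0]))=0$.

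Let $H=\operatorname{Hom}(\mathbb P^1,X,\infty\mapsto x)$. Consider the morphism $H\to T_xX\times X$ which records the derivative at $\infty$ and the value at $0$. By the vanishing above, it is smooth at $[f]$ (cf. [Ko1, II.1.7]). If $X$ is not quasi-projective, $H$ is an algebraic space, and we replace it by an étale scheme neighborhood to which $[f]$ lifts.

Identify $T_xX$ with $\mathbb A^n$ by the chart, and choose étale coordinates $t$ on $X$ near $y$. On an affine neighborhood of $[f]$, the derivative $w$ at $\infty$ and the coordinates $t$ of the value at $0$ extend to étale coordinates $(w,t,u)$. Invert this coordinate map on a small polydisc about $(0,t(y),u([f]))$.

Fixing $u$, we get an analytic family of curves with parameters $(t,w)$ and with the expansion required in (2.1). After shrinking the polydisc, compactness provides $R$. The map $\varphi$ is a section of the étale map $t$, hence an open embedding. Translating and rescaling $t$ proves (1).

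For (2), choose all the étale coordinates over $K$ and invert over $\mathbb C_K$. Since $K^{\rm sep}$ is dense in $\mathbb C_K$, we can move the center to an arbitrarily close point $(0,t',u')$ defined over $K^{\rm sep}$, keeping a fixed positive radius. By étaleness, the preimage of the new center is defined over a finite separable extension $L$. So are all Taylor coefficients of the inverse at that point. This gives a patch over $L$. Its core contains $y$ if $t'$ is close enough to $t(y)$. □

LEMMA 2.6. *For every patch $\Phi$ over $L$ there is a $\delta>0$ with the following property. Let $h,\lambda,w$ be $L$-analytic maps on $B(q^{-6})$, bounded by $\delta$, and put*
$$G(t)=\Phi\bigl(t+h(t),\lambda(t),w(t)\bigr).$$
*Let $L'=L$ or $\mathbb C_K$. Then every $L'$-point of the core is the image of an $L'$-point where $G$ is étale.*

*Proof.* The function $\varphi^{-1}\Phi(t+h,\lambda,w)-t$ is analytic near the compact set $\{|t|\le q^{-6},\ h=\lambda=w=0\}$ and vanishes on it. Hence $G=\varphi\circ(\mathrm{id}+\eta)$, where $\sup|\eta|$ tends to $0$ with $\delta$.

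For small $\delta$, Cauchy's inequalities show that on $|t|\le q^{-7}$ we have $|\eta|\le q^{-8}$, and that $\eta$ has Lipschitz constant at most $1/2$. So $\mathrm{id}+\eta$ is étale there. If $|t_0|<q^{-8}$, then $t\mapsto t_0-\eta(t)$ is a contraction of the $L'$-points of this closed polydisc. Its fixed point is the required preimage of $\varphi(t_0)$. □

## 3. Proof of the main theorem

We begin with a statement in which properness plays no role.

THEOREM 3.1. *Let $X$ be a smooth variety of dimension $n\ge1$ over a local field $K$. Assume that there is a very free $K$-morphism $f:\mathbb P^1\to X$ with $f(\infty)=x$. Then there is an entire map $F:\mathbb A^n\to X$ over $K$ which satisfies (1.2.1), (1.2.2) and the following.*

1. *If $L/K$ is finite separable or $L=\mathbb C_K$, then $F(L^n)=V(L)$, and each point of $V(L)$ has a preimage in $L^n$ where $F$ is étale.*
2. *If $X\subset\mathbb P^N$, then (1.2.5) holds.*

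The proof occupies (3.2)–(3.6). We apply (2.2) to the $n$ variables in cyclic order. Each step enlarges the range of one variable and barely changes the map on a large part of the old domain.

3.2. *The data.* Put
$$\ell_j=2^{2^j},\qquad\rho_j=q^{\ell_j},\qquad k_j=\ell_{j+n},\qquad R_j=2q^{k_{j-1}},\qquad\varepsilon_j=q^{-4k_{j-1}}.$$
Index the coordinates $z_j$ of $\mathbb A^n$ and the basis vectors $e_j$ by $j$ modulo $n$. Let
$$D_j=\{|z_i|<\rho_i\ \text{ for } i=j,\dots,j+n-1\}.$$
These polydiscs increase and exhaust $\mathbb A^n$. Let $A_j$ be a diagonal $K$-linear map taking $D_j$ onto $B(1)$.

The curve $f(\lambda+\lambda^{-1})$ shows that $x\in V(K)$. By (2.5) there is a patch $\Phi^0$ over $K$ with $\Phi^0(0,0,0)=x$. Choose $j_0\ge3$ so large that:

* for all $j\ge j_0$ we have $2^{n+5}(k_j+2)R_j^2\le\varepsilon_jq^{k_j/2}$ and $R_jk_j^2\le q^{2k_j}$;
* $\Phi^0$ is an $(R_{j_0},\varepsilon_{j_0})$-family of degree at most $k_{j_0}^2$;
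* $\Phi^0$ maps the set $|t|,|\lambda|,|w|\le2/\rho_{j_0}$ into the chart.

The first condition can be met because $k_j=k_{j-1}^2$. Here and below, conditions on degrees are omitted if no projective embedding is given.

There are only countably many finite separable extensions $L/K$ in $\mathbb C_K$. All the spaces $X(L)$ and $X(\mathbb C_K)$ are second countable. By (2.5), there is therefore a sequence of patches $\Phi^1,\Phi^2,\dots$ whose cores cover $V(\mathbb C_K)$, and such that each $V(L)$ is covered by the cores of those patches which are defined over $L$.

Let $\Phi^m$ be a patch over $L_m=K(\xi_m)$, with $\xi_m\ne0$. Choose $\beta_j\in K$ with $|\beta_j|=\rho_j^{3/2}$. Assign to the patches $\Phi^m$, $m\ge1$, distinct indices $j=j(m)>j_0$, each so large that:

* $\Phi^m$ is an $(R_j,\varepsilon_j)$-family, and $\delta=1/\rho_j$ works for it in (2.6);
* $[L_m:K]\le k_j$ and $[L_m:K]\deg\Phi^m\le k_j$;
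* $0$ and the conjugates $b$ of $\beta_j\xi_m$ are at mutual distances $\ge2\rho_j$, and $|b|+\rho_j\le\rho_j^2$.

3.3. *The induction.* We construct $(R_j,\varepsilon_j)$-families $\Phi_j$ over $D_j$, defined over $K$. Start with
$$\Phi_{j_0}(z,\lambda,w)=\Phi^0(A_{j_0}z,\lambda,w).$$

Given $\Phi_j$, write $D_j=S\times\{|z_j|<\rho_j\}$. Apply (2.2) to the variable $z_j$, with $\rho=\rho_j$ and $k=k_j$. On the disc centered at $0$ we use $\Phi_j$. If $j=j(m)$, we also use the family
$$\Phi^m\bigl(A_j(z-be_j),\lambda,w\bigr),\qquad b=\beta_j\xi_m,$$
on the disc centered at $b$, together with all its conjugates. The choices in (3.2) guarantee (2.2.1).

We obtain a map $\Psi_j(z,v)$ over $K$, where $z_j$ ranges over $\mathbb P^1$, the other coordinates over $S$, and $v$ over $B(\varepsilon_{j+1})$. It is a $(\rho_j^2,\varepsilon_{j+1})$-family over $S$. Set
$$\Phi_{j+1}(z,\lambda,w)=\Psi_j(z+\lambda e_j,w)\qquad\text{for }z\in D_{j+1}.$$
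This is defined for all $\lambda\in\mathbb P^1$, since translation is a morphism $\mathbb A^1\times\mathbb P^1\to\mathbb P^1$. We have $(z_j+\lambda)^{-1}=\lambda^{-1}+O(\lambda^{-2})$ and $\rho_j^2+\rho_{j+n}\le R_{j+1}$. Hence $\Phi_{j+1}$ is an $(R_{j+1},\varepsilon_{j+1})$-family over $D_{j+1}$.

3.4. *The limit.* For $j>j_0$, formula (2.2.2) on the central disc reads
$$\Psi_j=\Psi_{j-1}\circ\Theta_j,\qquad\Theta_j(z,v)=\bigl(z+(z_j/\gamma_j)^{k_j}e_{j-1},\ W_j(z,v)\bigr).\tag{3.4.1}$$
Here $|\gamma_j|=\rho_j/q^4$, the function $W_j$ is divisible by $z_j^{k_j-1}$, and $|W_j|\le\varepsilon_j/4$.

On $q^{-5}D_j\times B(\varepsilon_{j+1})$, the map $\Theta_j$ moves $z$ by at most $q^{-k_j}$. The sum of all these displacements is less than $1$. Therefore, for $l\ge j$, the compositions
$$\Theta_j\circ\Theta_{j+1}\circ\dots\circ\Theta_l(z,0)$$
are defined on $q^{-6}D_j$ and bounded independently of $l$.

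Since $K$ is locally compact, a bounded sequence of $K$-analytic functions on an open polydisc has a subsequence which converges coefficientwise. By Cauchy's inequalities it converges uniformly on smaller polydiscs. Passing to a diagonal subsequence of the indices $l$, we get limits $E_j=(\zeta_j,\omega_j)$ on $q^{-6}D_j$ such that
$$E_j=\Theta_j\circ E_{j+1},\qquad|\zeta_j(z)-z|\le1,\qquad|\omega_j|\le\varepsilon_j/4.$$
By (3.4.1), the formulas
$$F=\Psi_j\circ E_{j+1}\quad\text{on }q^{-6}D_{j+1}\qquad(j\ge j_0)$$
are compatible. They define an entire map over $K$.

The divisibility statement in (2.2) shows that $E_j(z)\equiv(z,0)$ and $F(z)\equiv\Phi^0(A_{j_0}z,0,0)$ modulo terms of order $\ge2$ in $z$. This proves (1.2.1). The curves
$$f_z(\lambda)=\Phi_{j+1}\bigl(\zeta_{j+1}(z),\lambda,\omega_{j+1}(z)\bigr)$$
are very free by (2.1). This proves (1.2.2) and the inclusion $F(L^n)\subset V(L)$.

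3.5. *The image.* Let $j=j(m)$ and $b=\beta_j\xi_m$. For $t\in B(q^{-6})$, the point $z(t)=be_j+A_j^{-1}t$ lies in $q^{-6}D_{j+1}$. The $j$th coordinate of $\zeta_{j+1}(z(t))$ is within $q^{-5}\rho_j$ of $b$. So (2.2.2), on the disc centered at $b$, gives
$$F(z(t))=\Phi^m\bigl(t+h(t),\lambda(t),w(t)\bigr).$$
The functions $h,\lambda,w$ are defined over $L_m$ and satisfy
$$|h|\le1/\rho_j,\qquad|\lambda|\le q^{-k_j},\qquad|w|\le q^{-k_j/2}.$$
All three bounds are at most $1/\rho_j$, so (2.6) applies. The choice of the patches now gives (3.1.1).

3.6. *The growth.* Let $X\subset\mathbb P^N$ and $d_j=\deg\Phi_j$. We claim that $d_j\le k_j^2$. This holds for $j=j_0$. If it holds for $j$, then (2.3.2) applies and gives
$$d_{j+1}\le k_j(k_j^2+k_j)\le k_j^4=k_{j+1}^2.$$

Write $\Psi_j=(P_0:\dots:P_N)$ as in (2.3.1), with $P_0$ monic in $z_j$. On $D_{j+1}\times B(\varepsilon_{j+1})$ we have
$$\log|P_l|\le k_j^4\log(2\rho_{j+n})=O(k_j^5).$$

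We also need a lower bound at the origin. Let $|z|\le1$. Applying (3.4.1) repeatedly, and then (2.2.2) for the first step, expresses $\Psi_j(z,0)$ as $\Phi^0(t,\lambda,w)$ with $|t|,|\lambda|,|w|\le2/\rho_{j_0}$. This point lies in the chart. Hence the monic polynomial $P_0(z_je_j,0)$ has no root with $|z_j|\le1$, and so $|P_0(0,0)|\ge1$.

The functions $P_l\circ E_{j+1}$ are homogeneous coordinates for $F$ on $q^{-6}D_{j+1}$. Thus $T_F(r)=O(k_j^5)$ whenever $q^{-6}\rho_j<r\le q^{-6}\rho_{j+1}$. In this range $\ell_j=O(\log r)$, and $k_j=\ell_j^{2^n}$. This proves (1.2.5) and completes the proof of (3.1). □

3.7. *Proof of* (1.2). The curve required in (3.1) exists by [Ko2, 1.4]. Over an algebraically closed field, any two points of $X$ lie on a very free curve ([Ko1, IV.3.9], [Ko2, 1.1–1.2]). Hence $V(\mathbb C_K)=X(\mathbb C_K)$, which gives (1.2.3).

It remains to identify $V(L)$ when $X$ is projective. It contains $x$ and lies in the $R$-equivalence class of $x$. For the reverse inclusion we use [Ko3, Thm. 23]. It implies that, on a smooth, projective, separably rationally connected variety of dimension $\ge3$ over a local field $L$, any two $R$-equivalent $L$-points are images of $L$-points under a very free $L$-morphism from $\mathbb P^1$. Apply this to $X\times\mathbb P^2$ and project to $X$. □

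*Remark* 3.8. Statements (1.2.1)–(1.2.3) and (1.2.5) also hold for smooth, geometrically irreducible, quasi-projective varieties which contain a very free curve over $\bar K$. Indeed, by [XX, 1.1] any two geometric points then lie on a very free curve. The proof of [Ko2, 1.4] uses properness only to find such a curve through $x$. Thus (3.1) applies.

## 4. Proof of the converse and of the corollaries

The proof of (1.4) needs an inequality of Bernstein–Walsh type. We derive it from the theorem of Izumi and Rees ([Re], [HS]), in the following form. Let $(A,\mathfrak m)$ be an excellent local domain whose completion is a domain, and let $\nu$ be a divisorial valuation centered at $\mathfrak m$. Then there is a constant $C$ such that $\nu(g)\le C(\operatorname{ord}_{\mathfrak m}g+1)$ for all $g\ne0$ in $A$.

For a form $P$ of degree $d$ on $\mathbb P^N$, write $\|P\|=|P|/\max_l|x_l|^d$.

LEMMA 4.1. *Let $K$ be $p$-adic, $X\subset\mathbb P^N$ a smooth integral closed subvariety, and $U\subset X^{\rm an}$ a neighborhood of a $K$-point. There is a constant $C_1$ such that $\sup_{X^{\rm an}}\|P\|\le C_1^d\sup_U\|P\|$ for every form $P$ of degree $d\ge1$ over $K$.*

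*Proof.* We may assume that $U$ is a small closed polydisc in étale coordinates, with radius in $|K^*|$, and that $|x_l/x_0|\le1$ on $U$. Let $\pi$ be a uniformizer of $K$. The Gauss norm of $U$ defines a valuation $v$ on $K(X)$ with $v(\pi)=1$.

Let $A=\bigoplus A_d$ be the image of $\mathcal O_K[x_0,\dots,x_N]$ in the homogeneous coordinate ring of $X$. Put $\mathfrak m=(\pi,x_0,\dots,x_N)$. The completion of $A_{\mathfrak m}$ is $\prod A_d$, which is a domain.

Extend $v$ to $K(X)(x_0)$ by
$$\nu\Bigl(\sum g_dx_0^d\Bigr)=\min_d\bigl(v(g_d)+d\bigr).$$
This valuation is centered at $\mathfrak m$. Its residue field has transcendence degree $\dim X+1=\dim A_{\mathfrak m}-1$ over $A/\mathfrak m$, so it is divisorial.

If $P$ is nonzero on $X$, scale it so that $P\in A_d\setminus\pi A_d$. Then $\sup\|P\|\le1$ and $\operatorname{ord}_{\mathfrak m}P=d$. The theorem of Izumi and Rees gives $v(P/x_0^d)\le2Cd$, as required. □

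4.2. *Proof of* (1.4). Suppose that $X$ is not rationally connected. By [CDP, 1.1], after a finite extension of $K$ there are a pseudoeffective line bundle $M$ and a nonzero map $\iota:M\to\Omega_X^m$, for some $m\ge1$. After a translation of $\mathbb A^n$, the given map $F$ is étale at $0$ and $\iota$ does not vanish at $F(0)$. Fix a small closed polydisc $Q_0$ about $0$ on which both properties hold.

Choose a projectively normal embedding of $X$ and put $H=\mathcal O_X(1)$. Choose $e\ge1$ and sections $\tau_l$ which generate $H^e\otimes M^{-1}$. Give this bundle the metric with $\max_l\|\tau_l\|=1$. This determines a continuous metric on $M$. Applying (4.1) to the sections $s\tau_l^a$, we get
$$\sup_{X^{\rm an}}\|s\|\le C_1^{ea+b}\sup_{F(Q_0)}\|s\|\qquad\text{for }s\in H^0(X,M^a\otimes H^b),\ a,b\ge1.\tag{4.2.1}$$

Let $Q\supset Q_0$ be the closed polydisc of a large radius $r\in|K^*|$, and let $\eta$ be its Gauss point. Tate algebras are factorial, so $F^*M$ and $F^*H$ have generators $\sigma$ and $\sigma'$ on $Q$. Write the pullback form $F^*\iota(\sigma)$ as $\sum_I\omega_I\,dz_I$. We claim that
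$$\max_I|\omega_I(\eta)|\le C_2\,r^{-m}\|\sigma(\eta)\|,\tag{4.2.2}$$
with $C_2$ independent of $r$.

To see this, cover $X^{\rm an}$ by the compact sets $X_i$ on which $|x_i|$ is maximal. On the affine set $(x_i\ne0)$, choose finitely many sections generating $M$. Their images under $\iota$ are combinations of the forms $dy_{l_1}\wedge\dots\wedge dy_{l_m}$, where $y_l=x_l/x_i$, with coefficients bounded on $X_i$. At each point of $X_i$, one of these generators has norm at least a fixed positive constant.

If $F(\eta)\in X_i$, then $|(y_l\circ F)(\eta)|\le1$. Every meromorphic function $g$ on $Q$ satisfies $|(\partial g/\partial z_j)(\eta)|\le|g(\eta)|/r$. These facts give (4.2.2).

On the compact set $Q_0$, the map $F^*M\to\Omega^m_{\mathbb A^n}$ vanishes nowhere. Hence $\|\sigma(z)\|\le C_3\max_I|\omega_I(z)|$ for $z\in Q_0$, with $C_3$ independent of $r$. Analytic functions on $Q$ attain their maximum at $\eta$. So (4.2.2) gives
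$$\|\sigma(z)\|\le C_2C_3\,r^{-m}\|\sigma(\eta)\|\qquad\text{for }z\in Q_0.$$

Put $C_4(r)=\sup_{Q_0}\|\sigma'\|/\|\sigma'(\eta)\|$. Write $F^*s=g\,\sigma^a\sigma'^b$ and apply the maximum principle to $g$. We obtain
$$\sup_{F(Q_0)}\|s\|\le(C_2C_3r^{-m})^a\,C_4(r)^b\,\sup_{X^{\rm an}}\|s\|.$$
Since $M$ is pseudoeffective, there are nonzero sections $s$ with $b/a$ arbitrarily small. Keeping $r$ fixed and comparing with (4.2.1), we conclude that $r^m\le C_1^eC_2C_3$. This is false for large $r$. □

4.3. *Proof of* (1.3). The map $F$ of (1.2) is étale at $0$, so its image lies in no proper subvariety of $X$. Pullback by $F$ gives the embedding in (1).

By [Ko2, 1.5] there are finitely many $R$-equivalence classes, and by [Ko2, 1.7] they are the connected components when $K=\mathbb R$. Apply (1.2.4) to one point in each class. □

4.4. *Proof of* (1.5). One implication is (1.2). For $p$-adic fields the other is (1.4). For $\mathbb R$ and $\mathbb C$, the growth condition implies that $F$ has order $0$. By [CW1], a complex projective manifold of dimension $n$ which receives a nondegenerate meromorphic map from $\mathbb C^n$ of order less than $2$ is rationally connected. □

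## References

[CDP] F. Campana, J.-P. Demailly and Th. Peternell, Rationally connected manifolds and semipositivity of the Ricci curvature, in *Recent Advances in Algebraic Geometry*, London Math. Soc. Lecture Note Ser. **417** (2015), 71–91.

[CW1] F. Campana and J. Winkelmann, Rational connectedness and order of non-degenerate meromorphic maps from $\mathbb C^n$, *Eur. J. Math.* **2** (2016), 87–95.

[CW2] F. Campana and J. Winkelmann, Dense entire curves in rationally connected manifolds (with an appendix by J. Kollár), *Algebr. Geom.* **10** (2023), 521–553.

[DE] P. G. Dixon and J. Esterle, Michael's problem and the Poincaré–Fatou–Bieberbach phenomenon, *Bull. Amer. Math. Soc.* **15** (1986), 127–187.

[DGX] Y.-H. Du, B. Guo and S.-Y. Xie, Algebraic approximation and Oka maps for rationally connected fibrations, arXiv:2609.11883.

[Go] A. Gournay, A Runge approximation theorem for pseudo-holomorphic maps, *Geom. Funct. Anal.* **22** (2012), 311–351.

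[HS] R. Hübl and I. Swanson, Discrete valuations centered on local domains, *J. Pure Appl. Algebra* **161** (2001), 145–166.

[Ko1] J. Kollár, *Rational Curves on Algebraic Varieties*, Springer, 1996.

[Ko2] J. Kollár, Rationally connected varieties over local fields, *Ann. of Math.* **150** (1999), 357–367.

[Ko3] J. Kollár, Specialization of zero cycles, *Publ. Res. Inst. Math. Sci.* **40** (2004), 689–708.

[KS] J. Kollár and E. Szabó, Rationally connected varieties over finite fields, *Duke Math. J.* **120** (2003), 251–267.

[Re] D. Rees, Izumi's theorem, in *Commutative Algebra*, MSRI Publ. **15**, Springer, 1989, 407–416.

[XX] J. Xu and Z. Xu, Very free curves on smooth open varieties, arXiv:2612.40710.
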